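\documentclass{article}
\usepackage[top=30truemm, bottom=30truemm, left=25truemm, right=25truemm]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{nota}[defi]{Notation}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\las}{\operatorname{las}}
\newcommand{\ter}{\operatorname{ter}}
\allowdisplaybreaks

\title{Limits of Terwilliger algebra bounds and of the Lasserre hierarchy for codes over association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Terwilliger algebras yield semidefinite programming bounds for codes, which refine the bound of Delsarte and form the first steps of the Lasserre hierarchy.
We prove that these bounds cannot reach the Gilbert--Varshamov bound, even with exponentially many base points.
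Consider codes of length $n$ and fixed relative distance over any association scheme, for instance binary codes or codes for a poset metric.
There is $\varepsilon>0$ such that, for large $n$, every level $k\le e^{\varepsilon n}$ of the hierarchy exceeds the Gilbert--Varshamov bound by a factor of at least $e^{\varepsilon n}$.
The main step is a lower bound for the Lasserre hierarchy that holds for every graph of girth at least five.
\end{abstract}

\section{Introduction}

Delsarte \cite{D} showed that the adjacency algebra of an association scheme bounds the size of its codes through a linear program.
The Terwilliger algebra \cite{Ter} enlarges the adjacency algebra by means of a base point.
Its irreducible representations are known for many constructions, among them direct and wreath products \cite{HKM, MX} and, by the work of Watanabe \cite{W}, the generalized wreath products of Bailey \cite{Bai}.
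A main application of such decompositions is due to Schrijver \cite{Sch}, who obtained from the Terwilliger algebra of the binary Hamming scheme a semidefinite program stronger than Delsarte's.
The method was extended to larger alphabets \cite{GST}, to quadruples \cite{GMS} and to several base points \cite{GLV}.
All these programs are relaxations of levels of the Lasserre, or sum-of-squares, hierarchy \cite{Las, Lau}, which converges to the size of a largest code.
It is a long-standing question whether the Gilbert--Varshamov bound gives the best possible rate of binary codes.
Samorodnitsky \cite{Sam} proved that Delsarte's program cannot show this, because its optimum is exponentially larger; see also \cite{NS}.
It is natural to ask whether the Terwilliger algebra, or a higher level of the hierarchy, can close the gap.
We know of no earlier result that excludes this.

This paper gives a negative answer.
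For codes of length $n$ and fixed relative distance over an arbitrary association scheme, the $k$-th level of the hierarchy exceeds the Gilbert--Varshamov bound by a factor $e^{\varepsilon n}$ for all $k\le e^{\varepsilon n}$ (see Theorem \ref{thm:codes}).
The constant $\varepsilon>0$ does not depend on $k$ or $n$.
Thus neither Schrijver's bound nor its analogues with up to exponentially many base points can prove that the Gilbert--Varshamov rate is optimal (see Corollaries \ref{cor:hamming} and \ref{cor:poset}).
The result comes from a theorem on graphs: for every graph of girth at least five with $v$ vertices and degrees less than $d$, the $k$-th level is at least $c_k\,v/d^{5/6}$, where $c_k>0$ depends only on $k$ (see Theorem \ref{thm:girth} and Corollary \ref{cor:girth}).
For locally sparse graphs $c_k^{-1}$ is polynomial in $k$.
Lower bounds of this kind are known for random graphs, with better exponents \cite{BHKKMP, JPRTX, KPX}, but ours requires no randomness.
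We do not construct codes, so the true optimal rate is not decided here.
Hierarchies that use the linearity of a code, such as that of \cite{CJJ}, are not covered.

Several ideas in the proof have earlier sources.
The local sparsity of the graph of a code problem was exploited in \cite{JV}, and removing short cycles by sampling is a standard device \cite{AKS}.
Compensating a hard-core constraint by a positive pair correlation appears in \cite{Sam, TS}.
Our moments modify the simple ones of \cite{MPW}, which are known to fail because of polynomials built on the neighbourhood of one vertex (an observation of Kelner; see \cite{BHKKMP}).
We overcome this obstruction by adding rare clusters, as in the point process of Neyman and Scott \cite{NeS}.
We then take the logarithm of the moment matrix by a Mayer expansion \cite{Rue}, so that only connected diagrams have to be estimated.

The sections are arranged as follows.
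Section 2 defines the bounds.
Section 3 constructs a candidate solution for a graph of girth at least five, and Section 4 expands its moment matrix in diagrams.
Sections 5 and 6 estimate the principal and the secondary diagrams.
Section 7 proves the theorem on graphs.
Section 8 extends it to graphs with few quadrangles, and Section 9 applies it to association schemes.
Section 10 treats Hamming schemes and generalized wreath products.

We end the introduction with some conventions.
Graphs are finite and simple, and logarithms are natural.
For a vertex $x$, let $N(x)$ be the set of its neighbours and put $\Gamma(x)=N(x)\cup\{x\}$.
A graph has girth at least five if it contains no cycle of length three or four.
For symmetric real matrices, $A\succeq B$ means that $A-B$ is positive semidefinite.

\section{Codes and semidefinite bounds}

In this section, we define the graphs and the bounds that we study.

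Let $\mathfrak{X}=(X,\{R_i\}_{i=0}^{e})$ be an association scheme with $|X|\ge2$ and valencies $\mathsf{k}_i$.
It need not be commutative.
A \emph{weight} on $\mathfrak{X}$ is a family of real numbers $w_0=0$ and $w_i>0$ $(1\le i\le e)$ such that $w_i=w_{i'}$ whenever $R_{i'}$ is the transpose of $R_i$.
Write $w(x,y)=w_i$ for $(x,y)\in R_i$, and let $\bar w=|X|^{-1}\sum_i\mathsf{k}_iw_i$ be the mean weight.
For $x,y\in X^n$ put $\partial(x,y)=\sum_{m=1}^n w(x_m,y_m)$.
For $\delta>0$, let $G_n(\delta)$ be the graph on $X^n$ in which distinct $x,y$ are adjacent if $\partial(x,y)<\delta n$.
Its independent sets are the codes of minimum distance at least $\delta n$.
The number $D_n=|\Gamma(x)|$ does not depend on $x$.
The \emph{Gilbert--Varshamov bound} states that there is a code of size at least $|X|^n/D_n$.

\begin{defi}\label{def:las}
Let $G$ be a graph with vertex set $V$ and let $k\ge1$.
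A real function $y$ on the subsets of $V$ of size at most $2k$ is \emph{$k$-feasible} if the following conditions hold:
\begin{enumerate}
\item[(L1)] $y(\emptyset)=1$, $y\ge0$, and $y(S)=0$ whenever $S$ is not independent;
\item[(L2)] the matrix $\bigl(y(S\cup T)\bigr)_{|S|,|T|\le k}$ is positive semidefinite.
\end{enumerate}
The \emph{$k$-th Lasserre bound} $\las_k(G)$ is the supremum of $\sum_{x\in V}y(\{x\})$ over all $k$-feasible $y$.
\end{defi}

For $r\ge0$, the \emph{Terwilliger bound with $r$ base points} $\ter_r(G)$ is the supremum of the same sum over the functions $y$ on sets of size at most $r+2$ that satisfy (L1) and
\begin{equation}\label{ter}
\Bigl(\sum_{A\subset C\subset B}(-1)^{|C\setminus A|}\,y(C\cup U\cup U')\Bigr)_{|U|,|U'|\le1}\succeq0
\qquad (A\subset B\subset V,\ |B|\le r).
\end{equation}
This is the block-diagonal hierarchy of \cite{GLV}.
For a Hamming scheme one may average $y$ over the automorphism group.
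Then $r=0$ gives Delsarte's bound.
For $r=1$, the part of \eqref{ter} indexed by vertices lies in the Terwilliger algebra at the base point, and one obtains the semidefinite constraints of \cite{Sch, GST} in the strengthened form of \cite{Lau}.

\begin{lem}\label{lem:basic}
Let $G$ be a graph with vertex set $V$.
\begin{enumerate}
\item If $|\Gamma(x)|\le d$ for all $x$, then $\las_k(G)\ge|V|/d$.
\item If $H$ is an induced subgraph of $G$, then $\las_k(G)\ge\las_k(H)$.
\item We have $\ter_r(G)\ge\las_{r+1}(G)$.
\end{enumerate}
\end{lem}
\begin{proof}
A maximal independent set $C$ has at least $|V|/d$ elements, and the indicator function of the subsets of $C$ is $k$-feasible.
This proves the first statement.
For the second, extend a feasible function by zero.
For the third, let $y$ be $(r+1)$-feasible.
Introduce commuting variables $\xi_x$ with $\xi_x^2=\xi_x$, write $\xi_S=\prod_{x\in S}\xi_x$, and extend $\xi_S\mapsto y(S)$ to a linear map $\tilde y$.
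The polynomial $p=\xi_A\prod_{x\in B\setminus A}(1-\xi_x)$ is idempotent, so the matrix \eqref{ter} has entries $\tilde y(p\xi_U\cdot p\xi_{U'})$.
Each $p\xi_U$ has degree at most $r+1$, so \eqref{ter} follows from (L2).
\end{proof}

\section{A candidate solution}

The following notation is in force in Sections 3--6.

\begin{nota}\label{nota:H}
Let $k,K$ be positive integers and let $d\ge1$.
Let $H$ be a graph of girth at least five with vertex set $V$.
Assume that $|\Gamma(x)|\le d$ for all $x$, and that every set of $m\le2k$ vertices spans at most $Km$ edges.
Put
\[
\Lambda=(10k)^{24K},\qquad \mu=d^{1/6}\Lambda^{-3},
\]
and assume $\mu\ge1$.
Define
\[
\rho=\frac{\mu}{d},\qquad b=\Lambda^3\mu,\qquad \theta=\frac{1}{\Lambda^6\mu^2d},\qquad \gamma=\frac{k^3\Lambda^5\mu^2}{d},\qquad t=\rho bk^2,
\]
and $s_j=bj^2$ for $1\le j\le k$.
\end{nota}

Direct substitution gives
\begin{equation}\label{par}
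\frac{\rho}{\gamma}\le\Lambda^{-1},\qquad
\frac{kt}{\gamma}=\Lambda^{-2},\qquad
\gamma^2\mu^2d\le\Lambda^{-2},\qquad
\theta k^3td^2\le\Lambda^{-2},\qquad
128k\gamma\le\theta b^4.
\end{equation}
We also have $\gamma\le1$, $td\ge1$ and $\rho s_j\le t$.
The girth condition is used through the following two facts:
\begin{enumerate}
\item[(G1)] if $x,x'$ are distinct and non-adjacent, then $|\Gamma(x)\cap\Gamma(x')|\le1$;
\item[(G2)] if $x\ne i$, then $|\Gamma(x)\cap N(i)|\le1$.
\end{enumerate}

A \emph{label} is a pair $\lambda=(i,j)$ with $i\in V$ and $1\le j\le k$.
Its \emph{centre} is $i$, and we write $s_\lambda=s_j$.
A \emph{block structure} on a finite family of vertices is a partition of the family in which every block is declared to be one of the following:
\begin{enumerate}
\item a \emph{single}, which has one member and weight $1$;
\item a \emph{pair}, which has two members at distance at most two and weight $\gamma$;
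\item a \emph{cluster}, which carries a label $\lambda=(i,j)$, has $m\ge1$ members, all lying in $N(i)$, and has weight $\theta s_\lambda^m$.
\end{enumerate}
Different clusters may carry the same label.
The weight of a block structure is the product of the weights of its blocks.
Let $c(S)$ be the sum of the weights of all block structures on a set $S$.
For $|S|\le2k$ define
\begin{equation}\label{y}
y(S)=\begin{cases}\rho^{|S|}c(S)&\text{if $S$ is independent},\\0&\text{otherwise}.\end{cases}
\end{equation}
Condition (L1) holds, and $y(\{x\})\ge\rho$ for all $x$.
Our task is to prove (L2).
The pairs will compensate for the large eigenvalues of $H$.
The clusters will compensate for the fact that the presence of $x$ empties all of $N(x)$.

\section{Diagram expansion}

In this section, we write the matrix in (L2) as an exponential.

Let $\mathcal{I}$ be the family of independent sets of size at most $k$.
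Let $\mathcal{R}$ be the commutative real algebra with basis $\{z_S\}_{S\in\mathcal{I}}$, where $z_Sz_T=z_{S\cup T}$ if $S\cap T=\emptyset$ and $S\cup T\in\mathcal{I}$, and $z_Sz_T=0$ otherwise.
We write $z_x=z_{\{x\}}$, and $z_S=0$ for $S\notin\mathcal{I}$.
We identify an element of the algebra $\mathcal{R}\otimes\mathcal{R}$ with its matrix of coefficients.
For such an element $F$ and a linear functional $\varphi$ on $\mathcal{R}$, put $F[\varphi]=(\varphi\otimes\varphi)(F)$.
A symmetric $F$ is positive semidefinite if and only if $F[\varphi]\ge0$ for all $\varphi$, and if and only if $F$ is a sum of elements $f\otimes f$.
The last description shows that \emph{products in $\mathcal{R}\otimes\mathcal{R}$ of positive semidefinite elements are positive semidefinite}.
Powers and exponentials below are taken in this algebra.

The rows of the matrix in (L2) indexed by non-independent sets vanish.
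Hence (L2) is equivalent to $M\succeq0$, where
\[
M=\sum_{S,T\in\mathcal{I}}\rho^{-|S|-|T|}\,y(S\cup T)\,z_S\otimes z_T.
\]

A \emph{node} is a vertex of $H$, called its \emph{site}, together with one of the three kinds \emph{left}, \emph{right} and \emph{double}.
Left and double nodes lie \emph{on the left side}, and right and double nodes lie \emph{on the right side}.

\begin{defi}\label{def:diagram}
A \emph{diagram} consists of the following data:
\begin{enumerate}
\item[(D1)] a set of nodes in which the nodes on the left side have distinct sites forming a set $S\in\mathcal{I}$, and the nodes on the right side have distinct sites forming a set $T\in\mathcal{I}$;
\item[(D2)] a block structure on these nodes, where the conditions on a block refer to the sites;
\item[(D3)] a set of \emph{links}, each joining a left node at some $x$ to a right node at a site in $\Gamma(x)$, such that no node is linked to two nodes of one cluster;
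\item[(D4)] a set of \emph{pins}, each joining a left (resp.\ right) node at some $i$ to a cluster that has centre $i$ and consists of right (resp.\ left) nodes.
\end{enumerate}
Its \emph{term} is $z_S\otimes z_T$ multiplied by the weight of the block structure, by $\rho^{-1}$ for each double node, and by $-1$ for each link and each pin.
\end{defi}

\begin{lem}\label{lem:sum}
The element $M$ is the sum of the terms of all diagrams.
\end{lem}
\begin{proof}
Fix $S,T\in\mathcal{I}$.
The nodes of a diagram with these sets are determined by the set $C\subset S\cap T$ of sites of the double nodes.
Fix $C$ and the block structure.
Say that a left node and a right node \emph{conflict} if their sites are equal or adjacent.
We claim that the sum of the signs over all choices of links and pins is $1$ if there is no conflict, and $0$ otherwise.

If some pin is possible, then there is a conflict, and adding or removing that pin shows that the sum is $0$.
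Assume that no pin is possible.
Suppose that a left node at $x$ conflicts with two right nodes of a cluster with centre $i$.
Then $x=i$ by (G2).
As no pin is possible, the cluster has a node on the left side.
Its site is adjacent to $x$, contrary to the independence of $S$.
The same holds with the sides exchanged.
Thus the restriction in (D3) is vacuous, and the sum is a product of one factor $1-1$ for each conflict.
This proves the claim.

There is no conflict exactly when $C=S\cap T$ and $S\cup T$ is independent.
In that case the block structures contribute $\rho^{-|S\cap T|}c(S\cup T)$, which is the coefficient of $z_S\otimes z_T$ in $M$.
\end{proof}

Blocks, links and pins divide a diagram into connected components.
Let $L$ be the sum of the terms of the connected diagrams that have nodes on both sides.
It is symmetric.

\begin{prop}\label{prop:exp}
If $\exp(L)\succeq0$, then $M\succeq0$.
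\end{prop}
\begin{proof}
The term of a non-empty diagram has square zero.
A set of connected diagrams whose terms have a non-zero product is the set of components of exactly one diagram, and that product is its term.
By Lemma \ref{lem:sum}, $M$ is therefore the exponential of the sum of the terms of the non-empty connected diagrams.
Those with nodes on one side only contribute $a\otimes1+1\otimes a$ for some nilpotent $a\in\mathcal{R}$.
Hence $M=(e^a\otimes e^a)\exp(L)$.
\end{proof}

\section{Principal diagrams}

In this section, we isolate the positive part of $L$.
For $x\in V$, a label $\lambda=(i,j)$ and $Y\subset N(i)$, define
\[
h_x=\prod_{v\in\Gamma(x)}(1-z_v)-1,\qquad
g_\lambda=\prod_{v\in N(i)}(1+s_\lambda z_v),\qquad
u_{\lambda,Y}=\begin{cases}z_Yg_\lambda&\text{if $Y\ne\emptyset$},\\g_\lambda-1&\text{if $Y=\emptyset$}.\end{cases}
\]

\begin{nota}\label{nota:feature}
The \emph{features} are the elements $z_x$, $h_x$ and $u_{\lambda,Y}$, regarded as an indexed family, so that a feature determines its subscripts.
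Their \emph{masses} are
\[
\omega(z_x)=\rho^{-1},\qquad \omega(h_x)=\gamma,\qquad \omega(u_{\lambda,Y})=\theta\,(s_\lambda/\rho)^{|Y|}.
\]
Put $\Phi=\sum_f\omega(f)\,f\otimes f$, summed over all features, and let $\Psi$ be the part of this sum that comes from the features $u_{\lambda,Y}$.
\end{nota}

No feature has a constant term, so $\Phi^{k+1}=0$.
For $m\ge1$ we have
\begin{equation}\label{power}
\Phi^m[\varphi]=\sum_{f_1,\dots,f_m}\omega(f_1)\cdots\omega(f_m)\,\varphi(f_1\cdots f_m)^2.
\end{equation}
Put $e_x=\sum_{v\in\Gamma(x)}z_v$ and
\[
I=\sum_xz_x\otimes z_x,\qquad A=\sum_xz_x\otimes e_x,\qquad E=\sum_xe_x\otimes e_x,\qquad B=\sum_{\operatorname{dist}(x,v)\le2}z_x\otimes z_v.
\]
Regarded as $V\times V$ matrices, $I$ is the identity and $E$ is the matrix square of $A$.

A diagram occurring in $L$ is \emph{principal} if it has no link and is one of the following:
a single consisting of a double node; a pair consisting of a left and a right node; one cluster.
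The terms of these three families sum to $\rho^{-1}I$, $\gamma B$ and $\Psi$, respectively.
For the last family, $Y$ is the set of sites of the double nodes.
All other diagrams in $L$ are \emph{secondary}.
We write $L=L_0+L_1$, where
\[
L_0=\rho^{-1}I+\gamma B+\Psi+A
\]
and $L_1$ is the sum of the terms of the secondary diagrams minus $A$.

\begin{lem}\label{lem:interpolation}
We have $\gamma\sum_xh_x\otimes h_x\preceq2\gamma E+\Psi$.
\end{lem}
\begin{proof}
Let $q_1,\dots,q_k$ be the Lagrange basis polynomials for the points $s_1,\dots,s_k$.
Then
\[
|q_j(0)|=\prod_{m\ne j}\frac{m^2}{|m^2-j^2|}=\frac{2\,k!^2}{(k-j)!\,(k+j)!}\le2,
\qquad
1\le\frac{q_j(-1)}{q_j(0)}=\prod_{m\ne j}\Bigl(1+\frac1{s_m}\Bigr)\le e^{2/b}\le1+\frac4b.
\]
Put $\alpha_j=(q_j(0)-q_j(-1))/s_j$, so that $|\alpha_j|\le8b^{-2}$.
Interpolating the monomials of degree less than $k$ gives $\sum_j\alpha_js_j=0$ and $\sum_j\alpha_js_j^m=(-1)^m$ for $2\le m\le k$.
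An independent subset of $\Gamma(x)$ with at least two elements lies in $N(x)$.
Therefore
\[
h_x=-e_x+\sum_{j=1}^k\alpha_j\,u_{(x,j),\emptyset}.
\]
By the Cauchy--Schwarz inequality,
$\varphi(h_x)^2\le2\varphi(e_x)^2+128kb^{-4}\sum_j\varphi(u_{(x,j),\emptyset})^2$.
The last inequality of \eqref{par} completes the proof.
\end{proof}

\begin{prop}\label{prop:principal}
We have $L_0\succeq\Phi/4$.
\end{prop}
\begin{proof}
Since $H$ has girth at least five, the matrix $E-B$ has entry $|N(x)|$ at $(x,x)$, entry $1$ at adjacent vertices, and zeros elsewhere.
Hence $B\succeq E-2dI$.
Completing the square gives $A\succeq-\frac{\gamma}{2}E-\frac1{2\gamma}I$.
By \eqref{par}, both $2\gamma d$ and $1/(2\gamma)$ are at most $1/(4\rho)$.
Thus
\[
L_0\succeq\frac1{2\rho}I+\frac\gamma2E+\Psi.
\]
On the other hand, $\Phi\preceq\rho^{-1}I+2\gamma E+2\Psi$ by Lemma \ref{lem:interpolation}.
\end{proof}

\section{Secondary diagrams}

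In this section, we bound $L_1$ by a polynomial in $\Phi$ with small coefficients.
Nodes that are attached in only one way are too numerous to be estimated individually, so we first sum over them exactly.

In a secondary diagram, an \emph{outer leaf} is a node that forms a single, has exactly one link and has no pin.
An \emph{inner leaf} is a left or right node of a cluster that has no link and no pin.
A node linked to an outer leaf is \emph{marked}.
Two outer leaves are linked only in a diagram consisting of two singles and one link.
The terms of these diagrams sum to $-A$, so each of them occurs twice in $L_1$.
In one copy we regard only the left node as a leaf, and in the other only the right node.

The \emph{skeleton} of a secondary diagram is obtained by deleting the leaves and their links.
It retains the marks and all clusters with their labels, even clusters that have become empty.
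It also records whether each cluster was \emph{two-sided}, or consisted of left nodes only, or of right nodes only.
The nodes of the skeleton, except the double nodes inside clusters, are its \emph{core nodes}.
The \emph{size} of a skeleton is the number of its core nodes plus the number of its clusters.

For each skeleton $\Sigma$ fix an ordering of its core nodes and clusters.
Its \emph{left list} consists of the following features, in the induced order:
\begin{enumerate}
\item $z_x$ for each core node at $x$ that lies on the left side and is not in a cluster;
\item $h_x$ for each marked right node at $x$;
\item $u_{\lambda,Y}$ for each cluster that had a node on the left side, where $\lambda$ is its label and $Y$ is the set of sites of its remaining nodes on the left side.
\end{enumerate}
The \emph{right list} is defined symmetrically.
Both lists are non-empty, and their lengths are at most the size of $\Sigma$.
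Let $\ell(\Sigma)$ and $r(\Sigma)$ be the products in $\mathcal{R}$ of the two lists.

\begin{lem}\label{lem:leaves}
We have $L_1=\sum_\Sigma w(\Sigma)\,\ell(\Sigma)\otimes r(\Sigma)$.
Here $w(\Sigma)$ is, up to sign, the product of $\gamma$ for each pair, $\rho^{-1}$ for each double node, and $\theta s_\lambda^m$ for each cluster with label $\lambda$ and $m$ remaining nodes.
\end{lem}
\begin{proof}
The diagrams with skeleton $\Sigma$ arise by attaching leaves.
To a marked node at $x$ we attach a non-empty set of outer leaves of the opposite kind, with sites in $\Gamma(x)$ and a factor $-1$ for each.
These choices sum to $h_x$.
On each side on which a cluster with label $\lambda=(i,j)$ had nodes, we attach a set of inner leaves with sites in $N(i)$ and a factor $s_\lambda$ for each.
This set must be non-empty if the cluster has no remaining node on that side.
Together with the remaining nodes, these choices sum to $u_{\lambda,Y}$.
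A combination of choices that violates (D1) has product zero in $\mathcal{R}\otimes\mathcal{R}$.
Every other combination gives a secondary diagram with skeleton $\Sigma$.
\end{proof}

The \emph{type} of an ordered skeleton is what is left when we forget the sites, the labels and the double nodes inside clusters.

\begin{lem}\label{lem:types}
There are at most $(10k)^{(4K+4)m}$ types of size $m$.
\end{lem}
\begin{proof}
Let there be $c$ core nodes and $q$ clusters.
We have $c,q\le2k$, and there are at most $2^m$ possibilities for $(c,q)$.
The kind, mark and block of a core node can be chosen in at most $6(1+c+q)\le30k$ ways.
A cluster has at most one pin, so its sides and its pin can be chosen in at most $3(c+1)\le9k$ ways.
The sites of the core nodes span at most $Kc$ edges.
An edge of $H$ carries at most two links, and a site carries at most one link between nodes at that site.
So there are at most $(2K+1)c$ links, and they can be chosen in at most $(c^2+1)^{(2K+1)c}$ ways.
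Since $60k\,(5k^2)^{2K+1}\le(10k)^{4K+4}$, the bound follows.
\end{proof}

\begin{lem}\label{lem:estimate}
Fix a type of size $m$, whose left and right lists have lengths $p$ and $p'$.
For every linear functional $\varphi$ on $\mathcal{R}$,
\[
\sum_{\Sigma}\bigl|w(\Sigma)\,\varphi(\ell(\Sigma))\,\varphi(r(\Sigma))\bigr|\le\Lambda^{-m/2}\,\Phi^p[\varphi]^{1/2}\,\Phi^{p'}[\varphi]^{1/2},
\]
where $\Sigma$ runs over the skeletons of this type.
\end{lem}
\begin{proof}
Let $\omega_\ell(\Sigma)$ and $\omega_r(\Sigma)$ be the products of the masses in the two lists.
Let $\kappa$ be the maximum of $w(\Sigma)^2/(\omega_\ell(\Sigma)\omega_r(\Sigma))$.
Let $n_\ell$ (resp.\ $n_r$) be the largest number of skeletons of the given type with a common left (resp.\ right) list.
By \eqref{power} and the Cauchy--Schwarz inequality, the left-hand side is at most
$(\kappa n_\ell n_r\,\Phi^p[\varphi]\,\Phi^{p'}[\varphi])^{1/2}$.
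It therefore suffices to prove
\begin{equation}\label{goal}
\kappa\,n_\ell\,n_r\le\Lambda^{-m}.
\end{equation}

By Notation \ref{nota:feature} and Lemma \ref{lem:leaves}, the quotient $w^2/(\omega_\ell\omega_r)$ is the product of
\begin{itemize}
\item $\rho$ for each left or right core node outside the clusters,
\item $\rho s_\lambda\le t$ for each core node in a cluster with label $\lambda$,
\item $\gamma^{-1}$ for each marked node,
\item $\gamma^2$ for each pair, and $\theta$ for each cluster that is not two-sided.
\end{itemize}
The factors that come from double nodes cancel.

We now count the skeletons with a given left list; the count for a right list is symmetric.
The list determines the sites of the core nodes on the left side outside the clusters, and the sites of the marked right nodes.
It also determines $\lambda$ and $Y$ for each cluster with a left side.
For each left core node in such a cluster we choose its site in $Y$, in at most $k$ ways.
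The other elements of $Y$ are then the sites of the double nodes.
At this point the sites of all left core nodes are known; they are distinct and pairwise non-adjacent.
It remains to find the labels of the clusters of right nodes, and the sites of the unmarked right core nodes, which we call \emph{free}.
A free node with a pin lies at the centre of a cluster of left nodes, which is known.
A free node with a link has at most $d$ possible sites.

We collect, block by block, all factors of $\kappa n_\ell n_r$.
Unmarked left core nodes are treated in the same way when we count for the right list.

\smallskip
\emph{Singles.}
The node of a single in a skeleton is not double, since a double single is a whole principal diagram.
If the node is marked, its factor is $\rho/\gamma$.
Otherwise, not being a leaf, it has a pin or at least two links.
By (G1) its site is then determined, and its factor is $\rho$.
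In both cases the factor is at most $\Lambda^{-1}$.

\smallskip
\emph{Pairs.}
A double node contributes $1$, and a marked node contributes $\rho/\gamma\le1$.
A free node with a link or a pin contributes at most $\rho d=\mu$.
A free node with neither has at most $d^2$ sites once its partner is placed, so it contributes at most $\rho d^2=\mu d$.
At most one node of the pair is of the last sort, for otherwise the pair would be the whole diagram and would not be secondary.
The factor of the pair is thus at most $\gamma^2\mu^2d\le\Lambda^{-2}$.

\smallskip
\emph{Two-sided clusters.}
Let the cluster have centre $i$ and $c$ core nodes.
No pin ends at this cluster, and the diagram is connected and secondary, so $c\ge1$.
The label is known from either list.
Suppose that a free right node of the cluster is linked to a left node at $x$.
The cluster had a node on the left side, with site in $N(i)$, so $x\ne i$ by (D1).
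Hence the site of the free node is determined, by (G2).
The factor of the cluster is therefore at most $(kt/\gamma)^c=\Lambda^{-2c}\le\Lambda^{-c-1}$.

\smallskip
\emph{One-sided clusters.}
Let the cluster consist of right nodes and have $c$ core nodes.
Its label is a centre together with one of $k$ indices.

If the cluster has no free node, then by connectedness it has a marked node or is the end of a pin.
Hence there are at most $d$ possible centres.
The factor is at most $\theta kd\,(kt/\gamma)^c\le\Lambda^{-2-2c}$, by \eqref{par} and $td\ge1$.

Suppose that it has free nodes.
For each free node without a pin select one of its links.
By (D3) the selected links end at distinct left nodes, so at most one of them ends at a node whose site is the centre.
Distinguish the corresponding free node if there is one, and an arbitrary free node otherwise.
There are at most $k$ choices for the distinguished node, $d$ for its site, and then $d$ for the centre.
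The sites of the other free nodes are determined, by their pins or by (G2).
Since the distinguished node is not marked, the factor is at most
\[
\theta k\cdot kd^2\cdot kt\cdot(kt/\gamma)^{c-1}\le\Lambda^{-2c}\le\Lambda^{-c-1}.
\]

\smallskip
Every block thus contributes at most $\Lambda^{-1}$ for each unit of size that it accounts for.
This proves \eqref{goal}.
\end{proof}

\begin{prop}\label{prop:secondary}
With $\eta=1/(64k)$, we have $L_1\succeq-\sum_{p=1}^k\eta^p\Phi^p$.
\end{prop}
\begin{proof}
We have $(10k)^{4K+4}\Lambda^{-1/2}\le(10k)^{-4}\le\eta/2$.
By Lemmas \ref{lem:leaves}, \ref{lem:types} and \ref{lem:estimate},
\[
|L_1[\varphi]|\le\sum_{m\ge1}\Bigl(\frac\eta2\Bigr)^m\sum_{p=1}^m\Phi^p[\varphi]\le\sum_{p\ge1}\eta^p\,\Phi^p[\varphi].
\]
The terms with $p>k$ vanish.
\end{proof}

\section{Graphs of girth at least five}

\begin{thm}\label{thm:girth}
Let $k,K$ be positive integers.
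Let $H$ be a graph of girth at least five with vertex set $V$ such that $|\Gamma(x)|\le d$ for all $x$.
Assume that every set of $m\le2k$ vertices spans at most $Km$ edges.
Then
\[
\las_k(H)\ge\frac{|V|}{(10k)^{72K}\,d^{5/6}}.
\]
\end{thm}
\begin{proof}
The right-hand side equals $\mu|V|/d$, with $\mu$ as in Notation \ref{nota:H}.
If $\mu<1$, the assertion follows from Lemma \ref{lem:basic}.
Assume $\mu\ge1$.
The function \eqref{y} satisfies (L1) and $\sum_xy(\{x\})\ge\rho|V|=\mu|V|/d$.
By Proposition \ref{prop:exp}, it remains to show $\exp(L)\succeq0$.

Put $Q(\tau)=\tau/4-\sum_{p=1}^k\eta^p\tau^p$.
Propositions \ref{prop:principal} and \ref{prop:secondary} give $L-Q(\Phi)\succeq0$, and hence $\exp(L-Q(\Phi))\succeq0$.
Write $\exp Q(\tau)=\sum_{m\ge0}F_m\tau^m$.
Differentiation gives $F_0=1$ and
\[
mF_m=\Bigl(\frac14-\eta\Bigr)F_{m-1}-\sum_{p=2}^mp\,\eta^pF_{m-p}\qquad(1\le m\le k).
\]
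We show by induction that $F_m\ge F_{m-1}/(16k)>0$ for $1\le m\le k$.
The induction hypothesis gives $F_{m-p}\le(16k)^{p-1}F_{m-1}$.
So the sum on the right is at most $\eta F_{m-1}\sum_{p\ge2}p\,4^{1-p}\le\eta F_{m-1}$.
Thus $mF_m\ge(\frac14-2\eta)F_{m-1}\ge F_{m-1}/16$, as claimed.

Since $\Phi\succeq0$ and $\Phi^{k+1}=0$, it follows that $\exp(Q(\Phi))\succeq0$.
Hence the product $\exp(L)=\exp(L-Q(\Phi))\exp(Q(\Phi))$ is positive semidefinite.
\end{proof}

\begin{cor}\label{cor:girth}
For every $k$ there is $c_k>0$ such that every graph $H$ of girth at least five with $v$ vertices and degrees less than an integer $d$ satisfies $\las_k(H)\ge c_k\,v\,d^{-5/6}$.
\end{cor}
\begin{proof}
The hypothesis on edges in Theorem \ref{thm:girth} always holds with $K=k$.
\end{proof}

Sparse random graphs, with their short cycles removed, have independence number $O(vd^{-1}\log d)$.
Corollary \ref{cor:girth} shows that a fixed level of the hierarchy cannot certify a bound of this strength for any graph of girth at least five once $d$ is large.

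\section{Graphs with few quadrangles}

In this section, we replace the girth condition by a counting condition.

\begin{thm}\label{thm:sample}
Let $G$ be a graph with $v$ vertices such that $|\Gamma(x)|=D$ for all $x$.
Let $0<\sigma\le24^{-4}$ and assume
\begin{equation}\label{quad}
\sum_{x'}|\Gamma(x)\cap\Gamma(x')|^2\le\sigma^3D^3\qquad\text{for all vertices $x$}.
\end{equation}
Put $R=\lceil6\log v/\log\sigma^{-1}\rceil$ and $K=16(R+1)^2$.
If $4k^2\le\sigma^{-1/4}$, then
\[
\las_k(G)\ge\frac{\sigma^{-1/24}}{13\,(10k)^{72K}}\cdot\frac vD.
\]
\end{thm}
\begin{proof}
The term $x'=x$ in \eqref{quad} gives $v\ge D\ge\sigma^{-3}$.
Call distinct vertices $x,x'$ \emph{close} if $|\Gamma(x)\cap\Gamma(x')|>\sigma D$.
By \eqref{quad}, each vertex is close to at most $\sigma D$ others.
Put $\Delta=\sigma^{-1/4}$ and $\pi=\Delta/D$, and let $W$ contain each vertex independently with probability $\pi$.
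Call $x\in W$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item $x$ is close to a vertex of $W$;
\item $W$ contains a triangle $x,a,x'$ in which $x$ and $a$ are not close;
\item $W$ contains a quadrangle $x,a,x',a'$ in which $a$ and $a'$ are not close;
\item $x$ has more than $8\Delta$ neighbours in $W$.
\end{enumerate}
Given $x\in W$, these events have probabilities at most $\sigma\Delta$, $\sigma\Delta^2$, $\sigma\Delta^3$ and $1/8$.
Their sum is at most $1/4$.
Let $H$ be the subgraph induced on the set $V$ of vertices of $W$ that are not bad.
The expectation of $|V|$ is at least $3\pi v/4$.
The graph $H$ contains no two close vertices, so it has girth at least five.
Its closed neighbourhoods have size at most $9\Delta$.

Let $\mathcal{E}$ be the event that, for some $1\le m\le2k$, the set $W$ contains an $m$-set $Z$ and $Rm$ further vertices, each adjacent to two members of $Z$ that are not close.
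For a given $Z$, at most $m^2\sigma D$ vertices of $G$ have this property.
Since $m^2\sigma\Delta\le\sigma^{1/2}$ and $\sigma^{R/2}\le v^{-3}$,
\[
\Pr(\mathcal{E})\le\sum_{m=1}^{2k}v^m(m^2\sigma\Delta)^{Rm}\le\sum_{m\ge1}v^{-2m}\le2v^{-2}.
\]
Thus $\mathcal{E}$ contributes at most $2/v\le\pi v/4$ to the expectation of $|V|$.
We can therefore fix $W$ such that $\mathcal{E}$ fails and $|V|\ge\pi v/2$.

Suppose that some set of at most $2k$ vertices of $H$ spans more than $K$ times as many edges.
By repeatedly deleting vertices of degree at most $K$, we obtain a subgraph $J$ with $m'\le2k$ vertices and minimum degree greater than $K$.
Choose each vertex of $J$ independently with probability $1/(2R+2)$.
The number of chosen neighbours of a vertex has mean $\nu\ge8(R+1)$ and variance at most $\nu$.
By Chebyshev's inequality, it is less than two with probability at most $4/\nu\le1/(2R+2)$.
Let $Z$ consist of the chosen vertices and the vertices with fewer than two chosen neighbours.
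For some outcome $|Z|\le m'/(R+1)$.
The other vertices of $J$, at least $R|Z|$ in number, each have two neighbours in $Z$.
Then $\mathcal{E}$ holds, a contradiction.

Hence Theorem \ref{thm:girth} applies to $H$ with $d=9\Delta$.
By Lemma \ref{lem:basic},
\[
\las_k(G)\ge\las_k(H)\ge\frac{\Delta v}{2D\,(10k)^{72K}(9\Delta)^{5/6}},
\]
and $2\cdot9^{5/6}<13$.
\end{proof}

\section{Codes over association schemes}

We return to the notation of Section 2 and fix $0<\delta<\bar w$.
For $\beta\ge0$ put $Z(\beta)=\sum_i\mathsf{k}_ie^{-\beta w_i}$.
The mean of $w$ under the probabilities $\mathsf{k}_ie^{-\beta w_i}/Z(\beta)$ decreases strictly from $\bar w$ to $0$ as $\beta$ grows.
Fix the unique $\beta>0$ for which it equals $\delta$, and put
\[
h(\delta)=\log Z(\beta)+\beta\delta,\qquad \Pi(x,x')=e^{-\beta w(x,x')}/Z(\beta)\quad(x,x'\in X).
\]
Each row of $\Pi$ is a probability distribution with entropy $h(\delta)$.
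Markov's inequality gives $D_n\le e^{nh(\delta)}$.
The law of large numbers, applied with a parameter slightly larger than $\beta$, gives the matching lower bound.
Thus
\begin{equation}\label{ball}
D_n=e^{nh(\delta)+o(n)}.
\end{equation}

\begin{lem}\label{lem:entropy}
There is $c>0$ such that, for all large $n$, the graph $G_n(\delta)$ satisfies \eqref{quad} with $\sigma=e^{-cn}$.
\end{lem}
\begin{proof}
Write $h=h(\delta)$ and let $\mathsf{H}$ denote Shannon entropy.
Let $U,U'$ be random elements of $X$ with $\mathbb{E}\,w(U,U')\le\delta$.
By Gibbs' inequality,
\[
\mathsf{H}(U'\mid U)\le\log Z(\beta)+\beta\,\mathbb{E}\,w(U,U')\le h.
\]
Equality throughout implies that the conditional law of $U'$ given $U$ is $\Pi(U,\cdot)$.

Let $\mathcal{P}$ be the compact set of laws of quadruples $(U_0,U_1,U_2,U_3)\in X^4$ such that $\mathbb{E}\,w(U_j,U_{j+1})\le\delta$ for all $j$ modulo $4$.
On $\mathcal{P}$ we have
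\[
\mathsf{H}(U_1,U_2,U_3\mid U_0)\le\mathsf{H}(U_1\mid U_0)+\mathsf{H}(U_3\mid U_0)+\mathsf{H}(U_2\mid U_0,U_1,U_3)\le3h.
\]
Suppose that equality holds throughout.
Given $U_0$, the elements $U_1,U_3$ are then independent with law $\Pi(U_0,\cdot)$, so $(U_1,U_3)$ takes every value in $X^2$.
Moreover, the conditional law of $U_2$ given $(U_0,U_1,U_3)$ equals both $\Pi(U_1,\cdot)$ and $\Pi(U_3,\cdot)$.
So all rows of $\Pi$ are equal.
This is impossible, because each row has its unique largest entry on the diagonal.
By compactness, the maximum of $\mathsf{H}(U_1,U_2,U_3\mid U_0)$ on $\mathcal{P}$ is $3h-4c$ for some $c>0$.

The left-hand side of \eqref{quad} counts the triples $(a,x',a')$ with $a,a'\in\Gamma(x)\cap\Gamma(x')$.
The empirical distribution of the $n$ coordinates of $(x,a,x',a')$ lies in $\mathcal{P}$, and there are at most $(n+1)^{|X|^4}$ such distributions.
By the method of types \cite[Chapter 2]{CK}, for given $x$ each of them arises from at most $\exp(n\mathsf{H}(U_1,U_2,U_3\mid U_0))$ triples.
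The count is thus at most $e^{(3h-4c)n+o(n)}$.
By \eqref{ball}, this is at most $e^{-3cn}D_n^3$ for large $n$.
\end{proof}

\begin{thm}\label{thm:codes}
Let $\mathfrak{X}$ be an association scheme on a set $X$ with $|X|\ge2$, let $w$ be a weight on $\mathfrak{X}$, and let $0<\delta<\bar w$.
There is $\varepsilon>0$ such that, for all large $n$ and all integers $1\le k\le e^{\varepsilon n}$,
\[
\ter_{k-1}(G_n(\delta))\ \ge\ \las_k(G_n(\delta))\ \ge\ e^{\varepsilon n}\,\frac{|X|^n}{D_n}.
\]
\end{thm}
\begin{proof}
The first inequality is part of Lemma \ref{lem:basic}.
For the second, apply Theorem \ref{thm:sample} with $\sigma=e^{-cn}$ from Lemma \ref{lem:entropy}.
The numbers $R=\lceil6c^{-1}\log|X|\rceil$ and $K=16(R+1)^2$ do not depend on $n$.
Put $\varepsilon=c/(2000K)$.
For large $n$ and $k\le e^{\varepsilon n}$ we have $\sigma\le24^{-4}$ and $4k^2\le\sigma^{-1/4}$.
Since $c/24>83K\varepsilon$, we also have
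\[
\frac{\sigma^{-1/24}}{13\,(10k)^{72K}}\ge\frac{e^{11K\varepsilon n}}{13\cdot10^{72K}}\ge e^{\varepsilon n}. \qedhere
\]
\end{proof}

\section{Special cases}

In this section, we specialize Theorem \ref{thm:codes} to two families of schemes.

\subsection{Hamming schemes}

Let $\mathfrak{X}$ be the one-class scheme on $q$ points, with $w_1=1$.
Then $\partial$ is the Hamming distance, $\bar w=1-1/q$, and $D_n=q^{nH_q(\delta)+o(n)}$, where $H_q$ is the $q$-ary entropy function.

\begin{cor}\label{cor:hamming}
Let $q\ge2$ and $0<\delta<1-1/q$.
There is $\varepsilon>0$ with the following property for all large $n$.
For $q$-ary codes of length $n$ and minimum distance at least $\delta n$, every Lasserre bound of level at most $q^{\varepsilon n}$, and every Terwilliger bound with at most $q^{\varepsilon n}$ base points, is at least
\[
q^{\,n(1-H_q(\delta)+\varepsilon)}.
\]
\end{cor}

The bounds of \cite{Sch, GST, Lau, GMS} are relaxations of a fixed level of the Lasserre hierarchy, so the same estimate holds for them.
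For large square $q$ and a range of $\delta$, the conclusion also follows from the existence of algebraic geometry codes \cite{TVZ}.
Corollary \ref{cor:hamming} holds for every $q$, including $q=2$, and for every $\delta$ in the stated range.

\subsection{Generalized wreath products}

Let $P$ be a non-empty finite poset, and for each $p\in P$ let $\mathfrak{X}_p$ be an association scheme on a set $X_p$ with $|X_p|\ge2$.
Their generalized wreath product is an association scheme on $X=\prod_pX_p$, by \cite{Bai} in the symmetric case and by \cite[Section 3]{W} in general.
The relation containing $(x,y)$ determines the anti-chain of maximal elements $p$ with $x_p\ne y_p$, and this anti-chain is symmetric in $x$ and $y$.
Let $w(x,y)$ be the size of the down-set that it generates.
Then $w$ is a weight, and $\partial$ is the poset metric \cite{BGL} of the disjoint union of $n$ copies of $P$.
When $P$ is a chain and the factors are equal one-class schemes, this is the metric of the ordered Hamming scheme \cite{MS}.

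\begin{cor}\label{cor:poset}
For every generalized wreath product, equipped with the poset metric, and every $0<\delta<\bar w$, there is $\varepsilon>0$ with the following property for all large $n$.
The Lasserre bounds of level at most $e^{\varepsilon n}$, and the Terwilliger bounds with at most $e^{\varepsilon n}$ base points, exceed the Gilbert--Varshamov bound for codes of length $n$ and minimum distance at least $\delta n$ by a factor of at least $e^{\varepsilon n}$.
\end{cor}

\begin{thebibliography}{99}
\small
\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, A note on Ramsey numbers, J. Combin. Theory Ser. A 29 (1980) 354--360.
\bibitem{Bai} R.~A.~Bailey, Generalized wreath products of association schemes, European J. Combin. 27 (2006) 428--435.
\bibitem{BHKKMP} B.~Barak, S.~Hopkins, J.~Kelner, P.~K.~Kothari, A.~Moitra and A.~Potechin, A nearly tight sum-of-squares lower bound for the planted clique problem, SIAM J. Comput. 48 (2019) 687--735.
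\bibitem{BGL} R.~A.~Brualdi, J.~S.~Graves and K.~M.~Lawrence, Codes with a poset metric, Discrete Math. 147 (1995) 57--72.
\bibitem{CJJ} L.~N.~Coregliano, F.~G.~Jeronimo and C.~Jones, A complete linear programming hierarchy for linear codes, Proc. ITCS 2022.
\bibitem{CK} I.~Csisz\'ar and J.~K\"orner, Information Theory: Coding Theorems for Discrete Memoryless Systems, 2nd ed., Cambridge University Press, 2011.
\bibitem{D} P.~Delsarte, An algebraic approach to the association schemes of coding theory, Philips Res. Rep. Suppl. 10 (1973).
\bibitem{GMS} D.~C.~Gijswijt, H.~D.~Mittelmann and A.~Schrijver, Semidefinite code bounds based on quadruple distances, IEEE Trans. Inform. Theory 58 (2012) 2697--2705.
\bibitem{GST} D.~Gijswijt, A.~Schrijver and H.~Tanaka, New upper bounds for nonbinary codes based on the Terwilliger algebra and semidefinite programming, J. Combin. Theory Ser. A 113 (2006) 1719--1731.
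\bibitem{GLV} N.~Gvozdenovi\'c, M.~Laurent and F.~Vallentin, Block-diagonal semidefinite programming hierarchies for 0/1 programming, Oper. Res. Lett. 37 (2009) 27--31.
\bibitem{HKM} A.~Hanaki, K.~Kim and Y.~Maekawa, Terwilliger algebras of direct and wreath products of association schemes, J. Algebra 343 (2011) 195--200.
\bibitem{JV} T.~Jiang and A.~Vardy, Asymptotic improvement of the Gilbert--Varshamov bound on the size of binary codes, IEEE Trans. Inform. Theory 50 (2004) 1655--1664.
\bibitem{JPRTX} C.~Jones, A.~Potechin, G.~Rajendran, M.~Tulsiani and J.~Xu, Sum-of-squares lower bounds for sparse independent set, Proc. FOCS 2021.
\bibitem{KPX} P.~K.~Kothari, A.~Potechin and J.~Xu, Sum-of-squares lower bounds for independent set on ultra-sparse random graphs, Proc. STOC 2024.
\bibitem{Las} J.~B.~Lasserre, An explicit equivalent positive semidefinite program for nonlinear 0-1 programs, SIAM J. Optim. 12 (2002) 756--769.
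\bibitem{Lau} M.~Laurent, Strengthened semidefinite programming bounds for codes, Math. Program. 109 (2007) 239--261.
\bibitem{MS} W.~J.~Martin and D.~R.~Stinson, Association schemes for ordered orthogonal arrays and $(T,M,S)$-nets, Canad. J. Math. 51 (1999) 326--346.
\bibitem{MPW} R.~Meka, A.~Potechin and A.~Wigderson, Sum-of-squares lower bounds for planted clique, Proc. STOC 2015.
\bibitem{MX} M.~Muzychuk and B.~Xu, Terwilliger algebras of wreath products of association schemes, J. Algebra 493 (2018) 146--163.
\bibitem{NS} M.~Navon and A.~Samorodnitsky, On Delsarte's linear programming bounds for binary codes, Proc. FOCS 2005.
\bibitem{NeS} J.~Neyman and E.~L.~Scott, Statistical approach to problems of cosmology, J. Roy. Statist. Soc. Ser. B 20 (1958) 1--43.
\bibitem{Rue} D.~Ruelle, Statistical Mechanics: Rigorous Results, Benjamin, 1969.
\bibitem{Sam} A.~Samorodnitsky, On the optimum of Delsarte's linear program, J. Combin. Theory Ser. A 96 (2001) 261--287.
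\bibitem{Sch} A.~Schrijver, New code upper bounds from the Terwilliger algebra and semidefinite programming, IEEE Trans. Inform. Theory 51 (2005) 2859--2866.
\bibitem{Ter} P.~Terwilliger, The subconstituent algebra of an association scheme, Part I, J. Algebraic Combin. 1 (1992) 363--388.
\bibitem{TS} S.~Torquato and F.~H.~Stillinger, New conjectural lower bounds on the optimal density of sphere packings, Experiment. Math. 15 (2006) 307--331.
\bibitem{TVZ} M.~A.~Tsfasman, S.~G.~Vl\u{a}du\c{t} and T.~Zink, Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound, Math. Nachr. 109 (1982) 21--28.
\bibitem{W} Y.~Watanabe, Terwilliger algebras of generalized wreath products of association schemes, preprint.
\end{thebibliography}

\end{document}
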